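\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Bessel functions and NLS on balls]{Bessel functions and the cubic Schr\"odinger equation on balls below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic Schr\"odinger equation on the unit ball of $\R^3$, with the Dirichlet boundary condition and no symmetry assumption on the data, is locally well-posed with an analytic flow in $H_0^s$ for $7/8<s\le1$. In particular, the defocusing flow on the energy space is Lipschitz on bounded sets for all times. On the Sobolev scale such a flow was known only for $s>1$ or for radial data.

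The main step is a bilinear Strichartz estimate on balls in $\R^d$ ($d\ge3$) which gains a power of the lower frequency over the semiclassical bound. Its proof reduces the ball to a weighted planar problem, which is treated by decoupling and by counting the lattice points that approximate the zeros of Bessel functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\pm|u|^2u,\qquad u|_{\partial\mathscr D}=0,\qquad u|_{t=0}=u_0,
\end{equation}
on a bounded smooth domain $\mathscr D\subset\R^3$. It is called uniformly well-posed in $H^s$ if the data in any bounded set have solutions on a common time interval, and these depend uniformly continuously on the data. Scaling suggests the threshold $s=1/2$. In the defocusing case (the sign ``$+$'') the conserved energy controls the $H^1$ norm.

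A basic question is whether, in a compact geometry, uniform well-posedness reaches the energy space and goes below it. On closed three-manifolds Burq, G\'erard and Tzvetkov \cite{BGT04} proved it for $s>1$. They also obtained global existence and uniqueness in $H^1$, by an argument that gives no uniform continuity. On bounded domains, following work of Planchon and Vega \cite{PV} and of Blair, Smith and Sogge \cite{BSS}, Planchon \cite{Pla} constructed an analytic flow for $s>1$, and in a Besov space logarithmically smaller than $H_0^1$. Ivanovici \cite{Iva} recovered the results for closed manifolds in a model convex domain. All these arguments use dispersion on time intervals of length $1/N$ at frequency $N$ and then add up the intervals, and none goes below $s=1$.

Better results are known when the eigenvalues are the values of a quadratic polynomial. One has $s>1/2$ on $\T^3$ (Bourgain \cite{Bou}), and $s>1/2$ on $S^3$ and $s>3/4$ on $S^2\times S^1$ (Burq, G\'erard and Tzvetkov \cite{BGT05b}). For radial data on the ball, where the eigenvalues are $\pi^2k^2$, Anton \cite{Anton} proved $s>1/2$. She also began the study of non-radial data. To our knowledge, uniform well-posedness for such data has remained open for every $s\le1$.

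In this paper we settle this question in the energy space and in a range below it. Denote by $\B$ the unit ball in $\R^d$ and by $\Delta$ its Dirichlet Laplacian. The spaces $X_T^{s,b}$ are recalled in Subsection \ref{sec:wp}.

\begin{theorem}\label{thm:nls}
Let $d=3$, $\mathscr D=\B$ and $7/8<s\le1$.
\begin{enumerate}
\item There is $b>1/2$ such that for every $A>0$ there is $T>0$ with the following property. If $\|u_0\|_{H_0^s}<A$, then \eqref{nls}, with either sign, has a unique solution in $X_T^{s,b}\subset C([-T,T];H_0^s(\B))$. The map $u_0\mapsto u$ is Lipschitz and real analytic.
\item If $s=1$ and the equation is defocusing, the solution is global. On every bounded time interval the flow is Lipschitz on bounded subsets of $H_0^1(\B)$.
\end{enumerate}
\end{theorem}

This is a consequence of the following estimates. For dyadic $N\ge1$, let $P_N$ be the spectral projector of $\sqrt{-\Delta}$ onto $[N,2N)$.

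\begin{theorem}\label{thm:bil}
For $d\ge3$, $N\ge L$ and $\epsilon>0$, we have
\begin{enumerate}
\item
\[
\big\|e^{it\Delta}P_Nf\;e^{it\Delta}P_Lg\big\|_{L^2([0,1]\times\B)}\lesssim_\epsilon L^{\frac d2-\frac58+\epsilon}\|f\|_2\|g\|_2;
\]
\item
\[
\big\|e^{it\Delta}P_Nf\big\|_{L^4([0,1]\times\B)}\lesssim_\epsilon N^{\frac d4-\frac13+\epsilon}\|f\|_2.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $d=3$ the two exponents are $7/8$ and $5/12$. The previous ones are $1$ (see \cite{Pla}) and $1/2$ (see \cite{PV}). We do not claim that $7/8$ is optimal. Remark \ref{rem:lower} shows that the threshold for a smooth flow is at least $7/12$, and we do not close this gap.
\end{remark}

Our starting point is the treatment of Weyl's law for balls by Guo \cite{Guo} and by Guo, Jiang, Wang and Yang \cite{GJWY}, which develops the method of Kuznetsov and Fedosov \cite{KF} and Colin de Verdi\`ere \cite{CdV}. They approximate the eigenvalues, with uniform errors, by the values of one homogeneous function on a shifted planar lattice. They then solve a planar counting problem in every dimension, with the multiplicities $\asymp n^{d-2}$ of the spherical harmonics as weights. We apply the same principle to the Schr\"odinger flow. What we count are \emph{pairs} of lattice points with a given total energy. For a use of separation of variables in $L^4$ bounds for spectral projectors on surfaces, see Chabert \cite{Cha}.

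One difficulty is that multiplicities cannot simply be put in as weights, since an $L^4$ norm sees the eigenfunctions and not just their number. We expand spherical harmonics in Gaussian beams along great circles. This bounds a product of two solutions on the ball by $L^4$ norms of planar sums, times a weight $M^{d-2}$ in which $M$ is the degree of the \emph{low} frequency factor. See Section \ref{sec:transfer}.

Another difficulty is that the eigenvalues have no arithmetic structure, so there is no divisor bound for the number of pairs. We use the oscillation of Bessel functions in the radial variable to decouple the planar sums into small cells. In a cell, elementary geometry is enough for the count. The count is in Section \ref{sec:zeros}, the planar estimates are in Section \ref{sec:planar}, and the theorems are proved in Section \ref{sec:main}. The decoupling inequality is proved independently in Section \ref{sec:dec}.

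\emph{Notations:} We write $f\lesssim g$ if $|f|\le Cg$, and $f\asymp g$ if also $g\lesssim f$. Constants may depend on $d$ and on a small fixed $\epsilon>0$, and $c_0$ denotes a small positive constant. We write $f\lessapprox g$ for $f\lesssim N^{C\epsilon}g$ in Section \ref{sec:planar}, and for $f\lesssim L^{C\epsilon}g$ in Section \ref{sec:main}, where $C$ depends only on $d$. The circle $\T=\R/2\pi\mathbb Z$ and the sphere carry probability measures. We put $\delta=d/2-1$.

\section{Zeros of Bessel functions and lattice counting}\label{sec:zeros}

A \emph{mode} is a pair $p=(n,k)$ of integers with $n\ge0$, $k\ge1$. We put $\nu=n+\delta$, denote by $j_p$ the $k$-th positive zero of $J_\nu$, and set
\[
\lambda_p=j_p^2,\qquad \ell_p=\lfloor\lambda_p\rfloor,\qquad c_p=\nu/j_p,\qquad\theta_p=(1-c_p^2)^{1/2},
\]
\[
\varphi_p(r)=\sqrt2\,J_\nu(j_pr)/|J_\nu'(j_p)|,\qquad e_p(\psi,t)=e^{i(n\psi-\ell_pt)}.
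\]
Then $\int_0^1\varphi_p^2\,r\dd r=1$. The eigenfunctions of $-\Delta$ are $r^{-\delta}\varphi_p(r)Y(\omega)$, with eigenvalue $\lambda_p$, where $Y$ is a spherical harmonic of degree $n$. The number $c_p$ is the turning point of $\varphi_p$.

\subsection{Approximations of zeros}

For $0<\gamma<\pi$ let
\[
\Gamma(\gamma)=\big(\cos\gamma,\ (\sin\gamma-\gamma\cos\gamma)/\pi\big).
\]
Since $\det(\Gamma,\Gamma')=\pi^{-1}\sin^2\gamma$, the formula $(\nu,\kappa)=j\Gamma(\gamma)$ defines polar coordinates on a cone containing $\{\nu\ge0,\kappa>0\}$. Define $H(\nu,\kappa)=j^2$. This is the square of the function $F_g$ in \cite[Section 4.2]{GJWY}.

\begin{lemma}\label{lem:approx}
There are positive numbers $\kappa_k=k-1/4+O(1/k)$ such that, uniformly in $p$,
\begin{equation}\label{fine}
\lambda_p=H(\nu,\kappa_k)+O(1).
\end{equation}
Moreover $\theta_p\asymp(k/j_p)^{1/3}$ and, with $w_p=(\nu,k-1/4)$,
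\begin{equation}\label{coarse}
\lambda_p=H(w_p)+O(\theta_p^{-4}).
\end{equation}
\end{lemma}

\begin{proof}
Take $\kappa_k=\frac{2}{3\pi}|a_k|^{3/2}$, where $a_k$ is the $k$-th zero of the Airy function. For $j_p\le2\nu$, Olver's uniform expansion of the zeros (\cite{Olv}, \cite[10.21.41]{DLMF}) says that $j_p=H(\nu,\kappa_k)^{1/2}+O(1/\nu)$. For $j_p\ge2\nu$ we have $k\asymp j_p$ and $j_p=H(w_p)^{1/2}+O(1/j_p)$; see \cite{Guo}. This gives \eqref{fine}. The other assertions follow from $\sin\gamma-\gamma\cos\gamma\asymp\gamma^3$ and the formula for $H_\kappa$ in the next lemma.
\end{proof}

\begin{lemma}\label{lem:H}
Let $w=j\Gamma(\gamma)$ with $0<\gamma\le\pi/2$, and $x=x_1\Gamma(\gamma)+x_2\Gamma'(\gamma)$.
\begin{enumerate}
\item At $w$ we have $H_\kappa=2\pi j/\sin\gamma$, $H_{\nu\nu}\asymp1$ and $H_{\kappa\kappa}=2\pi^2(1-2\cos^2\gamma)/\sin^4\gamma$.
\item If $|x_1|\le j/2$ and $|x_2|\le c_0j\gamma$, then
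\[
\frac{H(w+x)+H(w-x)}2=H(w)+x_1^2-x_2^2+O\Big(\frac{|x_1||x_2|^3}{j^2\gamma}+\frac{x_2^4}{j^2\gamma^2}\Big).
\]
\item If $w\pm x=j_\pm\Gamma(\gamma_\pm)$ with $j_\pm\asymp j$ and $|\gamma_+-\gamma_-|\le c_0\gamma$, then
\[
|x_1|\lesssim|j_+-j_-|+j|\gamma_+-\gamma_-|^2,\qquad|x_2|\lesssim j|\gamma_+-\gamma_-|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
One checks that $\Gamma''=\Gamma+2\cot\gamma\,\Gamma'$. Hence $\Gamma(\gamma+y)=A(y)\Gamma(\gamma)+B(y)\Gamma'(\gamma)$, where $A$ and $B$ solve the same equation and $(A,A',B,B')=(1,0,0,1)$ at $y=0$. For $|y|\lesssim c_0\gamma$ and $1\le i\le4$ the equation gives $A^{(i)}=O(\gamma^{2-i})$, $B^{(i)}=O(\gamma^{1-i})$ and $B'\asymp1$. Since $\gamma$ lies between $\gamma_+$ and $\gamma_-$, this proves (3).

The function $h(b)=H(\Gamma(\gamma)+b\Gamma'(\gamma))$ satisfies $h(B/A)=A^{-2}$, and $A''(0)=1$. So $h(b)=1-b^2+h_3b^3+O(b^4/\gamma^2)$ with $h_3=O(1/\gamma)$. By homogeneity, with $a=x_1/j$ and $b=x_2/j$,
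\[
j^{-2}H(w+x)=(1+a)^2-b^2+\frac{h_3b^3}{1+a}+O(b^4/\gamma^2).
\]
This proves (2), and shows that the Hessian of $H$ is $2(x_1^2-x_2^2)$.

The vectors $(1,0)$ and $(0,1)$ have coordinates
\[
(x_1,x_2)=\Big(\frac{\gamma}{\sin\gamma},-\frac{\sin\gamma-\gamma\cos\gamma}{\sin^2\gamma}\Big)\quad\text{and}\quad\Big(\frac{\pi}{\sin\gamma},\frac{\pi\cos\gamma}{\sin^2\gamma}\Big).
\]
Since $\sin\gamma-\gamma\cos\gamma=\int_0^\gamma y\sin y\dd y\le\frac\pi4\gamma\sin\gamma$, we get (1).
\end{proof}

\subsection{Counting pairs of zeros}

For a finite set $P$ of modes, let $K(P)$ be the best constant in
\[
\Big\|\sum_{p\in P}a_pe_p\Big\|_4^4\le K(P)\|a\|^4.
\]
Here and below $\|\cdot\|_4$ is the norm of $L^4(\T^2)$ and $\|a\|$ is the $\ell^2$ norm. The quantity $K(P)^{1/4}$ is subadditive in $P$. By Plancherel and Cauchy--Schwarz, $K(P)$ is at most the largest number, over $m$ and $\tau$, of pairs $(p_1,p_2)\in P^2$ with
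\begin{equation}\label{pairs}
n_1+n_2=m,\qquad\ell_{p_1}+\ell_{p_2}=\tau.
\end{equation}

Let $N$ be large. A set of modes with $j_p\asymp N$ and $\theta_p\asymp\theta$ is called an \emph{$(X,Z)$-cell} if the $j_p$ lie in an interval of length $O(X)$ and the $c_p$ lie in an interval of length $O(Z)$. By Lemma \ref{lem:approx} we always have $N\theta^3\gtrsim1$.

\begin{proposition}\label{prop:cell}
Suppose that
\begin{equation}\label{hyp}
\theta^{-2}\lesssim X\lesssim N,\qquad(N\theta)^{-1}\lesssim Z\lesssim(\theta/N)^{1/2},\qquad XZ\lesssim1.
\end{equation}
Then every $(X,Z)$-cell $P$ has $K(P)\lesssim\theta^2X$.
\end{proposition}

\begin{proof}
By \eqref{fine} and $H_{\nu\nu}\asymp1$, each choice of $(k_1,k_2)$ gives $O(1)$ solutions of \eqref{pairs}. So it suffices to count the pairs $(k_1,k_2)$. There are $O(1)$ of them if $N\theta^3$ is bounded, and we assume that $N\theta^3$ is large. By subadditivity we may also assume that $X/N$ is small.

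Put $Y=NZ/\theta$. Then $Y\gtrsim\theta^{-2}$, $Y^2\lesssim N/\theta$ and $XY\lesssim N/\theta$, and $Y/(N\theta)$ is small. Write $w_p=\tilde j_p\Gamma(\tilde\gamma_p)$. By \eqref{coarse},
\[
|\tilde j_p-j_p|\lesssim\theta^{-4}N^{-1}\lesssim X,\qquad|\cos\tilde\gamma_p-c_p|\lesssim\theta^{-4}N^{-2}\lesssim Z.
\]
So $\tilde j_p$ varies by $O(X)$, and $\tilde\gamma_p\asymp\theta$ varies by $O(Y/N)$.

For a solution of \eqref{pairs} write $w_{p_1}=w+x$ and $w_{p_2}=w-x$. Lemma \ref{lem:H} and \eqref{coarse} give
\begin{equation}\label{conic}
|x_1|\lesssim X,\qquad|x_2|\lesssim Y,\qquad H(w)+x_1^2-x_2^2=\tau/2+O(\theta^{-4}).
\end{equation}
The first coordinate of $w$ is fixed by $m$, and $H_\kappa\asymp N/\theta$. Hence $k_1+k_2$ takes $O(1+\theta X^2/N)$ values.

Fix this sum, and thereby $w$. Let $W=\min\{X,Y\}\gtrsim\theta^{-2}$. By \eqref{conic}, each of $|x_1|$ and $|x_2|$ lies in an interval of length $O(W)$. The integer $k_1-k_2$ is twice the second coordinate of $x$. This is a fixed linear form in $x_1,x_2$ with coefficients $O(\theta^2)$, so it takes $O(\theta^2W)$ values. The number of pairs is therefore
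\[
\lesssim(1+\theta X^2/N)\theta^2W\le\theta^2X(1+\theta XY/N)\lesssim\theta^2X.\qedhere
\]
\end{proof}

Near the centre of the ball the cells are long, and we need a second bound. It comes from the three-point argument of Jarn\'ik \cite{Jar}.

\begin{proposition}\label{prop:jar}
Suppose that $j_p\asymp N$ and $c_p\le3/5$ on $P$. For each degree $n$ that occurs in $P$, let the corresponding $j_p$ lie in an interval of length $X_n$. Then
\[
K(P)\lesssim\sum_n\big(1+X_nN^{-1/3}\big).
\]
\end{proposition}

\begin{proof}
Fix $n_1$ in \eqref{pairs}, and thereby $n_2$. Here $\theta_p\asymp1$, $H_\kappa\asymp N$ and $H_{\kappa\kappa}\asymp1$. So \eqref{coarse} shows that the solutions satisfy $k_2=f(k_1)+O(1/N)$, where $-f''\asymp1/N$ and $k_1$ ranges over an interval of length $O(1+X_{n_1})$.

Take three solutions whose abscissae have consecutive gaps $d_1,d_2\ge C$. Twice the area of their triangle is an integer. It equals a quantity $\asymp d_1d_2(d_1+d_2)/N$ plus an error $O((d_1+d_2)/N)$. For large $C$ it is nonzero, so $d_1+d_2\gtrsim N^{1/3}$. Thus an interval of length $N^{1/3}$ contains the abscissae of $O(1)$ solutions.
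\end{proof}

\section{Estimates of planar sums}\label{sec:planar}

In this section $N$ is large, all modes satisfy $j_p\asymp N$, and
\[
\Phi(r)=\sum_pa_p\varphi_p(r)e_p
\]
is regarded as a function on $\T^2$ depending on $r$.

\begin{proposition}\label{prop:planar}
\leavevmode
\begin{enumerate}
\item If $\theta_p\asymp\theta$ and the $j_p$ lie in an interval of length $X\ge1$, then
\[
\int_{N^{-1+4\epsilon}}^1\|\Phi(r)\|_4^4\,r\dd r\lessapprox\big(\theta^{-2}+\min\{X,N^{2/3}\}\big)\|a\|^4.
\]
\item Without these restrictions, for $N^{-1+4\epsilon}\le r\le1$,
\[
\|\Phi(r)\|_4^4\lessapprox(N/r)^{3/2}\|a\|^4.
\]
\end{enumerate}
\end{proposition}

We first decompose each mode according to the distance from its turning point. Fix a dyadic $\rho\in[N^{-1+4\epsilon},1]$ and put $\alpha_0=N^\epsilon(N\rho)^{-1/3}\le N^{-\epsilon/3}$. Let $r\in[\rho/2,\rho]$. If $r\le c_p-\rho\alpha_0^2$, then $\varphi_p(r)=O(N^{-100})$ by \eqref{phi}. For each $p$ we cover the rest of $[\rho/2,\rho]$ by a Whitney family of disjoint dyadic intervals $I$, with $O(1)$ intervals of each length. Writing $|I|=\rho\alpha^2$, each of them is of one of two types:
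\begin{itemize}
\item[(a)] $\alpha\gtrsim\alpha_0$, and $r-c_p\asymp|I|$ on $I$;
\item[(b)] $\alpha\asymp\alpha_0$, and $|r-c_p|\lesssim|I|$ on $I$.
\end{itemize}
We say that $p$ is \emph{attached} to these intervals. Put
\[
D=(N/\rho\alpha)^{1/2}.
\]
If $\rho\le1/2$, then attached modes have $c_p\le3/5$ and $\theta_p\asymp1$. In type (a) we have $\theta_p^2\ge1-c_p\gtrsim\rho\alpha^2$, and in type (b) we have $\rho\alpha\lessapprox N^{-1/3}\lesssim\theta_p$. It follows that attached modes satisfy
\begin{equation}\label{Dsize}
\theta_p^{-2}\lesssim(N/\theta_p)^{1/2}\lessapprox D\lesssim N^{2/3}\rho^{-1/3}\lesssim N\theta_p.
\end{equation}

\begin{lemma}\label{lem:local}
Suppose that the modes in $\Phi$ are attached to $I$ and are as in Proposition \ref{prop:planar}(1). Then
\[
\int_I\Big(\|\Phi\|_4^4+(N\alpha)^{-4}\|\partial_r\Phi\|_4^4\Big)r\dd r\lessapprox\big(\theta^{-2}+\min\{X,D,N^{2/3}\}\big)\|a\|^4.
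\]
\end{lemma}

\begin{proof}
We may assume that all modes are of the same type. Let $r_0$ be the left endpoint of $I$.

\emph{Step 1: removing the amplitudes.} Put $A=(\theta\rho\alpha)^{-1/2}$. On $I$, the bound \eqref{phi} and the equation
\begin{equation}\label{ode}
\varphi_p''+r^{-1}\varphi_p'+(\lambda_p-\nu^2/r^2)\varphi_p=0
\end{equation}
give $|\varphi_p^{(i)}|\lessapprox(N\alpha)^iA$ for $i=0,1,2$. We claim that each of $\varphi_p$ and $\varphi_p'/(N\alpha)$ is a sum of at most two terms
\[
b_p(r)e^{\pm iS_p(r)},\qquad|b_p|+|I||b_p'|\lessapprox A.
\]
In type (b) take $S_p=0$, and note that $N\alpha|I|\lessapprox1$. In type (a) put
\[
\xi=(\ell_p-\nu^2/r^2)^{1/2}\asymp N\alpha,\qquad S_p(r)=\int_{r_0}^r\xi,\qquad b_p=\tfrac12e^{-iS_p}(\varphi_p-i\varphi_p'/\xi).
\]
Then $\varphi_p=2\operatorname{Re}(b_pe^{iS_p})$ and $\varphi_p'=2\operatorname{Re}(i\xi b_pe^{iS_p})$. By \eqref{ode},
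\[
b_p'=\frac i2e^{-iS_p}\Big[\frac{\varphi_p'}{\xi}\Big(\frac1r+\frac{\xi'}{\xi}\Big)+\frac{(\lambda_p-\ell_p)\varphi_p}{\xi}\Big].
\]
Since $1/r$, $|\xi'|/\xi$ and $1/\xi$ are all $O(1/|I|)$, the claim follows.

Write $b_p(r)=b_p(r_0)+\int_{r_0}^rb_p'$ and use Minkowski's inequality. Since $A^4\rho|I|=\theta^{-2}$, it suffices to prove, for arbitrary coefficients and $f(r)=\sum a_pe^{\pm iS_p(r)}e_p$, that
\begin{equation}\label{goal}
\frac1{|I|}\int_I\|f(r)\|_4^4\dd r\lessapprox\big(1+\theta^2\min\{X,D,N^{2/3}\}\big)\|a\|^4.
\end{equation}

\emph{Step 2: localizing the degree.} Put $h=Nr_0\alpha$. All modes satisfy $r_0^2\ell_p=\nu^2+O(h^2)$. Split $f=\sum_Ef_E$, where $\nu$ runs over an interval $E$ of length $h$. For two modes,
\[
2r_0^2(\ell_{p_1}+\ell_{p_2})=(\nu_1+\nu_2)^2+(\nu_1-\nu_2)^2+O(h^2).
\]
So the frequency of $e_{p_1}e_{p_2}$ determines $|\nu_1-\nu_2|$ up to $O(h)$. The products $f_Ef_{E'}$ therefore have boundedly overlapping spectra, and $\|f(r)\|_4^2\lesssim\sum_E\|f_E(r)\|_4^2$. This is the C\'ordoba--Fefferman argument. By Minkowski's inequality we may assume that $|\nu-\nu_0|\le h$ for some fixed $\nu_0\lesssim N\rho$.

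\emph{Step 3: reduction to $(D,1/D)$-cells.} Put $R=Nr_0\alpha^3$. In type (b) we have $R\lessapprox1$. There $j_p$ varies by $O(N\alpha)=O(R^{1/2}D)$, and $c_p$ by $O(|I|)=O(R^{1/2}/D)$. So the modes form $\lessapprox1$ cells of the required size.

In type (a) we introduce the affine functions of $(n,\ell_p)$
\[
\zeta_1=\frac{\nu-\nu_0}{h},\qquad\zeta_2=\frac{\ell_p-(2\nu_0\nu-\nu_0^2)/r_0^2}{N^2\alpha^2},
\]
both of which are $O(1)$. Write $r=r_0(1+\alpha^2s)$. Then $\xi^2=N^2\alpha^2G(s,\zeta)$, where
\[
G=\zeta_2-\zeta_1^2+\frac{1-(1+\alpha^2s)^{-2}}{\alpha^2}\Big(\frac{\nu_0}{Nr_0}+\alpha\zeta_1\Big)^2.
\]
Thus $S_p=R\Psi(s,\zeta)$ with $\Psi=\int_0^s\sqrt G$. The derivatives of $G$ are bounded, and $G\asymp1$ at every mode. So the modes are covered by $O(1)$ squares of a fixed small side, on the doubles of which $G\asymp1$. There the Hessian of $\partial_s\Psi=\sqrt G$ in $\zeta$ is the form
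\[
y\mapsto-\frac{y_1^2}{(1+\alpha^2s)^2G^{1/2}}-\frac{(\nabla_\zeta G\cdot y)^2}{4G^{3/2}}.
\]
It is uniformly negative definite because $\partial_{\zeta_2}G=1$. After a linear change of the variables $(\psi,t)$, Theorem \ref{thm:dec} reduces \eqref{goal} to modes in a square of side $R^{-1/2}$.

On such a square $\nu$ varies by $O(\rho D)$, and $E_p=\lambda_p-\nu^2/r_0^2$ varies by $O(N\alpha D)$. Hence $j_p$ varies by $O(D)$. Next, $E_p\asymp N^2\alpha^2$, so $c_p^2=r_0^2(1-E_p/\lambda_p)$ varies by $O(\rho^2\alpha D/N)=O(\rho/D)$. If $\alpha$ is small, then $c_p\asymp\rho$, and $c_p$ varies by $O(1/D)$. If $\alpha\asymp1$, then $c_p=\nu/j_p$ varies by $O(\rho D/N)=O(1/D)$. So the square gives a $(D,1/D)$-cell.

\emph{Step 4: counting.} It remains to bound $K(P)$ for such a cell $P$. By \eqref{Dsize}, $P$ splits into $\lessapprox1$ cells with parameters
\[
X'=\min\{X,D\}+\theta^{-2},\qquad Z'=\min\{1/D,(\theta/N)^{1/2}\},
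\]
and these satisfy \eqref{hyp}. Proposition \ref{prop:cell} gives $K(P)\lessapprox1+\theta^2\min\{X,D\}$. This proves \eqref{goal} if $\rho=1$, since then $D\lesssim N^{2/3}$.

If $\rho\le1/2$, we also use Proposition \ref{prop:jar}. As $c_p\lesssim\rho$, the number of degrees in $P$ is $O(1+N/D+\rho D)=O(N^{2/3})$. Let $\mathcal J$ and $\mathcal C$ be the intervals containing the $j_p$ and the $c_p$. We may take for $X_n$ the length of $\{j\in\mathcal J:\nu/j\in\mathcal C\}$. Then
\[
\sum_nX_n=\int_{\mathcal J}\#\{n:\nu\in j\mathcal C\}\dd j\lesssim D(1+N/D)\lesssim N.
\]
Hence $K(P)\lesssim N^{2/3}$, which completes the proof of \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:planar}]
There are $O(\log N)$ values of each of $\rho$, $|I|$ and $\theta$, and we treat them separately. Each mode is attached to $O(1)$ intervals of a given length. So (1) follows by summing Lemma \ref{lem:local} over $I$.

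For (2), let $\Phi_I$ be the part of $\Phi$ attached to $I$. Since $1/|I|\lesssim N\alpha$, Lemma \ref{lem:local} and \eqref{Dsize} give
\begin{align*}
\sup_I\|\Phi_I\|_4^4&\lesssim\frac1{|I|}\int_I\|\Phi_I\|_4^4\dd r+\int_I\|\Phi_I\|_4^3\|\partial_r\Phi_I\|_4\dd r\\
&\lessapprox\frac{N\alpha}{\rho}D\|a\|^4\lesssim(N/\rho)^{3/2}\|a\|^4.
\end{align*}
A given $r$ lies in $O(\log N)$ of the intervals.
\end{proof}

\section{From balls to planar sums}\label{sec:transfer}

Let $\mathcal Z$ be the set of vectors $z=z'+iz''$ with $z',z''\in\R^d$ orthonormal, equipped with its rotation invariant probability measure. The function $(\omega\cdot z)^n$ is a spherical harmonic of degree $n$, concentrated along the great circle through $z'$ and $z''$. A beta integral gives
\begin{equation}\label{beta}
\int_{\mathcal Z}|\omega\cdot z|^{2y}\dd z=\int_{S^{d-1}}|\omega\cdot z|^{2y}\dd\omega\asymp(1+y)^{-\delta},\qquad y\ge0.
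\end{equation}
The harmonics of degree $n$ form an irreducible representation of dimension $\asymp(n+1)^{2\delta}$. By Schur's lemma and \eqref{beta} there is $C_n\asymp(n+1)^{3\delta/2}$ such that
\[
Y\mapsto Y^\sharp(z)=C_n\int Y(\omega)\overline{(\omega\cdot z)^n}\dd\omega
\]
is an isometry into $L^2(\mathcal Z)$. Its adjoint has norm one and inverts it:
\begin{equation}\label{inv}
Y(\omega)=C_n\int_{\mathcal Z}Y^\sharp(z)(\omega\cdot z)^n\dd z.
\end{equation}

Fix $\chi\in C_c^\infty(1/2,4)$ equal to $1$ on $[1,2]$. For $\Lambda\ge1$ and a function $g(z,\psi)$ on $\mathcal Z\times\T$, with Fourier coefficients $\hat g(z,n)$ in $\psi$, define
\[
T_\Lambda g(\omega)=\Lambda^{3\delta/2}\sum_{n\ge0}\chi\Big(\frac{n+1}{\Lambda}\Big)\int_{\mathcal Z}\hat g(z,n)(\omega\cdot z)^n\dd z.
\]
For $M\ge1$, partition $S^{d-1}$ into sets $B$ of diameter $O(1/M)$ and measure $\asymp M^{1-d}$. The next lemma is in the spirit of the wave packet norms of Smith \cite{Smi}. The point is that its constant does not depend on $\Lambda$.

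\begin{lemma}\label{lem:beam}
For all $\Lambda,M\ge1$,
\[
\sum_B\Big(\int_B|T_\Lambda g|^2\dd\omega\Big)^2\lesssim M^{-1}\|g\|_{L^2_zL^4_\psi}^4.
\]
\end{lemma}

\begin{proof}
Different degrees are orthogonal, so $T_\Lambda$ is bounded from $L^2_zL^2_\psi$ to $L^2(S^{d-1})$ uniformly in $\Lambda$. By interpolation of mixed norms \cite{BP}, it suffices to prove that for each $B$
\begin{equation}\label{endpoint}
\int_B|T_\Lambda g|^2\dd\omega\lesssim M^{-1}\qquad\text{if }\|g\|_{L^2_zL^\infty_\psi}\le1.
\end{equation}
For $\Lambda\ge8$, summation by parts in $n$ bounds the kernel of $T_\Lambda$, for any $A$, by
\begin{equation}\label{kernel}
C_A\Lambda^{3\delta/2}|\omega\cdot z|^{\Lambda/8}\,\Lambda\big(1+\Lambda|\psi-\arg(\omega\cdot z)|\big)^{-A},
\end{equation}
where the distance is taken in $\T$. Cauchy--Schwarz in $z$ and \eqref{beta} give $|T_\Lambda g|\lesssim\Lambda^\delta$. This is also clear for $\Lambda<8$. Since $M^{2\delta}M^{1-d}=M^{-1}$, we get \eqref{endpoint} when $\Lambda\le8M$.

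Let $\Lambda>8M$ and fix $\omega_0\in B$. Write $g=g_1+g_2$, where $g_1$ is the restriction of $g$ to $|\psi-\arg(\omega_0\cdot z)|\le C/M$. The squared $L^2$ norm of $g_1$ is $O(1/M)$, so its contribution is acceptable.

Now let $\omega\in B$. If $|\omega\cdot z|\ge1/2$ and $C$ is large, then $|\psi-\arg(\omega\cdot z)|\ge1/M$ on the support of $g_2$. The integral of \eqref{kernel} in $\psi$ then gains a factor $(\Lambda/M)^{1-A}$. If $|\omega\cdot z|<1/2$, then $|\omega\cdot z|^{\Lambda/8}\le2^{-\Lambda/16}|\omega\cdot z|^{\Lambda/16}$. Taking $A=\delta+1$, we conclude that $|T_\Lambda g_2(\omega)|\lesssim\Lambda^\delta(\Lambda/M)^{-\delta}=M^\delta$. This proves \eqref{endpoint}.
\end{proof}

Consider two finite sums over modes,
\begin{equation}\label{uv}
u=r^{-\delta}\sum_p\varphi_p(r)Y_p(\omega)e^{-i\ell_pt},\qquad v=r^{-\delta}\sum_q\varphi_q(r)\widetilde Y_q(\omega)e^{-i\ell_qt},
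\end{equation}
in which each harmonic has the degree of its mode.

\begin{proposition}\label{prop:transfer}
Suppose that the degrees satisfy $\Lambda\le n+1<2\Lambda$ in $u$, and $M\le n+1<2M$ in $v$. There are coefficients with $\int|a_p(z)|^2\dd z\asymp\|Y_p\|_2^2$ and $\int|b_q(z)|^2\dd z\asymp\|\widetilde Y_q\|_2^2$ such that the planar sums
\[
U_z(r)=\sum_pa_p(z)\varphi_p(r)e_p,\qquad V_z(r)=\sum_qb_q(z)\varphi_q(r)e_q
\]
satisfy, for every $r$,
\begin{equation}\label{master}
r^{d-1}\int_\T\int_{S^{d-1}}|uv|^2\dd\omega\dd t\lesssim r\Big(\frac Mr\Big)^{d-2}\int_{\mathcal Z}\|U_z(r)\|_4^2\dd z\int_{\mathcal Z}\|V_z(r)\|_4^2\dd z.
\end{equation}
\end{proposition}

\begin{proof}
Put $a_p=\Lambda^{-3\delta/2}C_nY_p^\sharp$, and define $b_q$ in the same way with $M$. By \eqref{inv}, for fixed $r$ and $t$ we have $u=r^{-\delta}T_\Lambda U$ and $v=r^{-\delta}T_MV$.

Spherical polynomials of degree $O(M)$ are reproduced by a kernel of size $O(M^{d-1}(1+M\operatorname{dist}(\omega,\omega'))^{-A})$ for any $A$; see \cite[Section 2.6]{DX}. It follows that
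\[
\sum_B\sup_B|v|^4\lesssim M^{2(d-1)}\sum_B\Big(\int_B|v|^2\dd\omega\Big)^2.
\]
By Cauchy--Schwarz in $B$ and Lemma \ref{lem:beam},
\[
\int|uv|^2\dd\omega\le\sum_B\sup_B|v|^2\int_B|u|^2\dd\omega\lesssim M^{d-2}r^{-4\delta}\|U\|_{L^2_zL^4_\psi}^2\|V\|_{L^2_zL^4_\psi}^2.
\]
Now integrate in $t$, and apply the Cauchy--Schwarz and Minkowski inequalities.
\end{proof}

\section{Bilinear estimates and well-posedness}\label{sec:main}

\subsection{Estimates on balls}

\begin{proof}[Proof of Theorem \ref{thm:bil}]
A combination of eigenfunctions of frequency $O(L)$ satisfies
\begin{equation}\label{bern}
\|v\|_{L^\infty(\B)}\lesssim L^{d/2}\|v\|_{L^2(\B)},
\end{equation}
by the heat kernel bound. So we may assume that $L$ is large. Expanding $e^{-i(\lambda_p-\ell_p)t}$ in a power series, we may replace $\lambda_p$ by $\ell_p$ and $[0,1]$ by $\T$. Thus $u$ and $v$ are given by \eqref{uv}, with $j_p\in[N,2N)$ and $j_q\in[L,2L)$. We normalize their coefficients in $L^2$, and must prove
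\begin{equation}\label{target}
\int_\T\int_\B|uv|^2\lessapprox L^{d-2+3/4}.
\end{equation}

The time frequencies of $v$ are $O(L^2)$ and its degrees are $O(L)$. The product of harmonics of degrees $n$ and $n'$ contains only degrees in $[n-n',n+n']$. By orthogonality in $(\omega,t)$ we may therefore assume that, in $u$, the $\ell_p$ lie in an interval of length $L^2$ and the degrees in an interval of length $L$. The $j_p$ then lie in an interval of length
\[
X=1+L^2/N.
\]
Each of $u$ and $v$ now has $O(\log L)$ dyadic classes of degrees. So we may assume that they are as in Proposition \ref{prop:transfer}. Put $r_*=L^{-1+4\epsilon}$.

\emph{Case 1: the region $r\le r_*$.} By \eqref{small}, $v$ is negligible here unless $M\lesssim L^{4\epsilon}$. Using orthogonality again, we may then restrict $u$ to $\lessapprox1$ consecutive degrees. By \eqref{phi} and \eqref{bern}, the modes of $u$ with $c_p>3/5$ are negligible. Since $X\lesssim L\le N$, Proposition \ref{prop:jar} gives $K\lessapprox L^{2/3}$ for the sets of modes of both $u$ and $v$.

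By \eqref{small} and \eqref{norm}, $r^{-2\delta}\varphi_q(r)^2\lesssim L^{d-1}$. By \eqref{inner}, $\int_0^{r_*}\varphi_p^2\,r\dd r\lesssim r_*$. Hence \eqref{master} bounds the contribution of this region by
\begin{equation}\label{centre}
\lessapprox L^{2/3}L^{d-1}r_*\lessapprox L^{d-2+2/3}.
\end{equation}

From now on $r\ge r_*$. By \eqref{phi}, $v$ is negligible where $M\ge CLr$. So we may replace the weight $(M/r)^{d-2}$ in \eqref{master} by $L^{d-2}$.

\emph{Case 2: $r\ge r_*$ and $N\ge L^{10}$.} In $u$, the $j_p$ vary by $O(1)$ and the $c_p$ by $O(L/N)$. Since $\theta_p^2\gtrsim N^{-2/3}$, all the $\theta_p$ are comparable to one number $\theta$. The modes form a cell with parameters $\theta^{-2}$ and $L/N+1/(N\theta)$, and these satisfy \eqref{hyp}. So Proposition \ref{prop:cell} gives
\[
\|U_z(r)\|_4^2\lesssim\sum_p|a_p(z)|^2\varphi_p(r)^2.
\]
Apply Proposition \ref{prop:planar}(2), at frequency $L$, to $V_z$. The contribution is then
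\[
\lessapprox L^{d-2+3/4}\sup_p\int_0^1\varphi_p(r)^2r^{1/4}\dd r\lesssim L^{d-2+3/4},
\]
by \eqref{inner} and the normalization of $\varphi_p$.

\emph{Case 3: $r\ge r_*$ and $N<L^{10}$.} Now $N^\epsilon\lessapprox1$, and we may assume that $\theta_p\asymp\theta$ in $u$. For $E\subset[r_*,1]$, let $\|\cdot\|_E$ be the norm of $L^4(E\times\T^2)$, with the measure $r\dd r$ on $E$. By \eqref{master}, Cauchy--Schwarz and Minkowski, the contribution of $r\in E$ is
\begin{equation}\label{holder}
\lesssim L^{d-2}\int_{\mathcal Z}\|U_z\|_E^2\dd z\int_{\mathcal Z}\|V_z\|_E^2\dd z.
\end{equation}
We have $\min\{L^2/N,N^{2/3}\}\le L^{4/5}$. So Proposition \ref{prop:planar}(1) gives
\begin{equation}\label{both}
\|U_z\|_E^4\lessapprox(\theta^{-2}+L^{4/5})\|a(z)\|^4,\qquad\|V_z\|_E^4\lessapprox L^{2/3}\|b(z)\|^4.
\end{equation}
For the second bound we have split $v$ into $O(\log L)$ classes according to $\theta_q\gtrsim L^{-1/3}$.

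If $\theta^{-2}\le L^{5/6}$, take $E=[r_*,1]$. Then \eqref{holder} is $\lessapprox L^{d-2}(L^{5/6}L^{2/3})^{1/2}=L^{d-2+3/4}$.

If $\theta^{-2}>L^{5/6}$, take $E=[1-N^\epsilon\theta^2,1]$. Outside $E$ the function $u$ is negligible by \eqref{phi}. Proposition \ref{prop:planar}(2) gives $\|V_z\|_E^4\lessapprox\theta^2L^{3/2}\|b(z)\|^4$. Then \eqref{holder} is $\lessapprox L^{d-2}(\theta^{-2}\theta^2L^{3/2})^{1/2}=L^{d-2+3/4}$. This proves \eqref{target}, and hence (1).

If $N=L$, the second bound in \eqref{both} applies to both factors. Together with \eqref{centre}, it gives \eqref{target} with $2/3$ in place of $3/4$. This is (2).
\end{proof}

\subsection{Well-posedness in dimension three}\label{sec:wp}

Let $d=3$. The space $X^{s,b}$ has the norm
\[
\|u\|_{X^{s,b}}=\|(-\Delta)^{s/2}e^{-it\Delta}u\|_{H^b(\R;L^2(\B))},
\]
and $X_T^{s,b}$ consists of the restrictions of its elements to $[-T,T]$. For $1/2<s\le1$, the domain of $(-\Delta)^{s/2}$ is $H_0^s(\B)$. We follow the scheme of \cite{Bou} and \cite[Section 2]{BGT05a}.

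Fix $7/8<s_1<s\le1$. By the transfer principle of \cite[Section 2]{BGT05a}, Theorem \ref{thm:bil} bounds $\|P_Nu\,P_Lv\|_{L^2(\R\times\B)}$ by $L^{7/8+\epsilon}$ times the $X^{0,b}$ norms, for any $b>1/2$. By \eqref{bern} and $X^{0,1/4}\subset L^4_tL^2_x$, it is also bounded by $L^{3/2}$ times the $X^{0,1/4}$ norms. Interpolation gives $b'\in(8/17,1/2)$ such that
\begin{equation}\label{xbil}
\|P_Nu\,P_Lv\|_{L^2(\R\times\B)}\lesssim\min\{N,L\}^{s_1}\|u\|_{X^{0,b'}}\|v\|_{X^{0,b'}}.
\end{equation}
Choose $b$ with $1/2<b<1-b'$.

\begin{lemma}\label{lem:tri}
We have $\|u_1\bar u_2u_3\|_{X^{s,-b'}}\lesssim\prod_{i=1}^3\|u_i\|_{X^{s,b}}$.
\end{lemma}

\begin{proof}
We argue by duality and dyadic decomposition. Let $w_i=P_{N_i}w_i$ for $0\le i\le3$, with $N_1\ge N_2\ge N_3$. Let $w_0$ have norm one in $X^{0,b'}$, and the others norm one in $X^{0,b}$. Denote by $F$ the product of $w_1,w_2,w_3$, with any one factor conjugated. We must estimate
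\[
\mathcal I=N_0^s(N_1N_2N_3)^{-s}\Big|\int_\R\int_\B F\,\bar w_0\Big|.
\]

If $N_0\le CN_1$, apply \eqref{xbil} to $w_0w_2$ and to $w_1w_3$. This gives $\mathcal I\lesssim(N_0/N_1)^s(N_2N_3)^{s_1-s}$, which is summable against $\ell^2$ sequences in $N_0$ and $N_1$.

Let $N_0>CN_1$ with $C$ large. The modulation of a component $e^{i\tau t}\phi$, where $-\Delta\phi=\lambda\phi$, is $|\tau+\lambda|$. The integral vanishes if all four modulations are below $c_0N_0^2$. So we may assume that one factor has modulation at least $c_0N_0^2$.

Suppose that this factor is $w_i$ with $i\ge1$. Its $L^2$ norm is then $O(N_0^{-2b})$. If $i=1$ or $2$, we put $w_i$ in $L^2$, put $w_3$ in $L^\infty$, and apply \eqref{xbil} to the other two. If $i=3$, we put $w_3$ in $L^2_tL^\infty_x$, put $w_1$ in $L^\infty_tL^2_x$, and apply \eqref{xbil} to $w_0w_2$. In each case
\[
\mathcal I\lesssim N_0^{s-2b}N_1^{s_1-s}N_2^{-s}N_3^{3/2-s}\lesssim N_0^{s-2b}.
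\]

Suppose that the factor is $w_0$. Its $L^2$ norm is then $O(N_0^{-2b'})$. By \eqref{xbil} and \eqref{bern},
\[
(N_1N_2N_3)^{-s}\|F\|_{L^2}\lesssim N_1^{-s}N_2^{s_1-s}N_3^{3/2-s}\le N_1^{-1/4}.
\]
Also $F(t)\in H_0^1(\B)$, so $\|P_{N_0}F\|_{L^2}\le N_0^{-1}\|\nabla F\|_{L^2}\lesssim N_0^{-1}N_1^4$. The geometric mean of the two bounds, with weights $16/17$ and $1/17$, gives $\mathcal I\lesssim N_0^{s-2b'-1/17}$.

Both exponents of $N_0$ are negative, and for each $N_0$ there are $O(\log^3N_0)$ triples $(N_1,N_2,N_3)$. The sum converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nls}]
For $T\le1$, the Duhamel operator maps $X_T^{s,-b'}$ to $X_T^{s,b}$ with norm $O(T^{1-b-b'})$; see \cite[Section 2]{BGT05a}. By Lemma \ref{lem:tri}, the integral form of \eqref{nls} is a contraction on a ball of radius $O(A)$ in $X_T^{s,b}$, once $T^{1-b-b'}A^2$ is small. The same estimates give uniqueness and Lipschitz dependence. The contraction is a real polynomial in $(u_0,u)$, so its fixed point is analytic in $u_0$. This proves (1).

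Let $s=1$. Projecting the data and the nonlinearity onto the first $m$ eigenfunctions gives contractions with the same constants, which converge pointwise to the original one. Their fixed points therefore converge to $u$ in $C([-T,T];H_0^1)$. They conserve the energy, and hence so does $u$. In the defocusing case the $H_0^1$ norm stays bounded, and iterating (1) proves (2).
\end{proof}

\begin{remark}\label{rem:lower}
Whispering gallery modes, which were used in \cite{BGT03} to prove instability on the disk, limit any improvement of Theorem \ref{thm:nls}. Let $\phi$ be the normalized eigenfunction with $p=(n,1)$ and $Y$ proportional to $(\omega_1+i\omega_2)^n$. By \eqref{phi}, half of its mass lies in $1-r\lesssim n^{-2/3}$. With \eqref{beta} this gives $\|\phi\|_4^4\gtrsim n^{2/3+1/2}$. The cubic term in the expansion of the flow at the origin, evaluated at $\phi$, has a component of size $|t|\,\|\phi\|_4^4$ along $\phi$. So a $C^3$ flow in $H^s$ requires $n^{s+7/6}\lesssim n^{3s}$, that is, $s\ge7/12$.
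\end{remark}

\section{A decoupling inequality}\label{sec:dec}

This section is independent of the others. The inequality below is a translation invariant case of variable coefficient decoupling, for which see \cite{BHS,ILX,GGM}. We include a proof, by the iteration of Pramanik and Seeger \cite{PS}, since we need the result for exponential sums and uniformly in the phase.

Let $Q\subset\R^2$ be a square and $I$ an interval, both of size $\asymp1$. Let $\Psi(s,\zeta)$ be real and smooth on $I\times2Q$, with bounded derivatives up to order $10$, and suppose that $\partial_s\nabla_\zeta^2\Psi$ is uniformly definite. For $R\ge1$, consider a finite sum over points $\zeta\in Q$,
\[
f(x,s)=\sum_\zeta a_\zeta e^{i(x\cdot\zeta+R\Psi(s,\zeta))}.
\]
Write $f_\sigma$ for the part with $\zeta\in\sigma$. Let $[f(s)]^4$ be the mean value of $|f(x,s)|^4$ over $x\in\R^2$, and put $[f]_I^4=\int_I[f(s)]^4\dd s$.

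\begin{theorem}\label{thm:dec}
If $Q$ is partitioned into squares $\sigma$ of side $\asymp R^{-1/2}$, then for every $\epsilon>0$
\[
[f]_I^2\lesssim R^\epsilon\sum_\sigma[f_\sigma]_I^2.
\]
The constant depends only on $\epsilon$ and the bounds above.
\end{theorem}

\begin{proof}
We use the theorem of Bourgain and Demeter \cite[Theorem 1.1 and Section 7]{BD} in the following local form. Let $\phi$ have bounded $C^3$ norm and uniformly definite Hessian on the unit square. Let $g=\sum a_\zeta e^{i(x\cdot\zeta+\tau\phi(\zeta))}$ and $T\ge1$. Then, for squares $\sigma$ of side $\asymp T^{-1/2}$,
\begin{equation}\label{BD}
\Big(\int_0^T[g(\tau)]^4\dd\tau\Big)^{1/2}\lesssim T^\epsilon\sum_\sigma\Big(\int_\R\frac{[g_\sigma(\tau)]^4}{(1+|\tau|/T)^{100}}\dd\tau\Big)^{1/2}.
\end{equation}
This is the usual weighted inequality on balls of radius $T$, averaged over translations in $x$.

We also use two elementary facts. First, adding an affine function of $\zeta$ to the phase does not change $[\,\cdot\,]$. Second, suppose that the frequencies lie in a square of side $\beta$, and that a function $m$ satisfies $|\nabla^im|\le A\beta^{-i}$ for $i\le3$ on the doubled square. Then multiplying the coefficients by $m(\zeta)$ increases $[\,\cdot\,]$ by a factor $O(A)$, since it is convolution with a kernel of $L^1$ norm $O(A)$.

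Let $\sigma$ be a square of side $\beta\ge R^{-1/2}$. We claim that
\begin{equation}\label{step}
[f_\sigma]_I^2\lesssim(R^{1/2}\beta)^\epsilon\sum_{\sigma'\subset\sigma}[f_{\sigma'}]_I^2,
\end{equation}
where the squares $\sigma'$ have side $\beta'\asymp\beta^{1/2}R^{-1/4}$. By the first fact we may subtract from $\Psi(s,\cdot)$ its first order Taylor polynomial at the centre of $\sigma$. By Minkowski's inequality it suffices to prove \eqref{step} with $I$ replaced by a subinterval $J=[s_0,s_0+h]$, where $h\asymp(R^{1/2}\beta)^{-1}$. For $s\in J$,
\[
R\Psi(s,\zeta)=R\Psi(s_0,\zeta)+R(s-s_0)\partial_s\Psi(s_0,\zeta)+E(s,\zeta),
\]
with $|\nabla_\zeta^iE|\lesssim\beta^{-i}$ on $2\sigma$ for $i\le3$. Let $g$ be obtained from $f_\sigma$ by deleting $E$. The second fact gives $[g(s)]\asymp[f_\sigma(s)]$ and $[g_{\sigma'}(s)]\asymp[f_{\sigma'}(s)]$ on $J$.

Rescale $\sigma$ to the unit square. Then $g$ has the form required in \eqref{BD}, with $\phi=\beta^{-2}\partial_s\Psi(s_0,\cdot)$, $\tau=R\beta^2(s-s_0)$ and $T=R\beta^2h\asymp R^{1/2}\beta$. The resulting squares are the $\sigma'$. Since $Rh\beta'^2\asymp1$, the two facts also give
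\[
[g_{\sigma'}(s)]\lesssim(1+|s-s'|/h)^3[g_{\sigma'}(s')]\qquad\text{for all }s,s'\in\R.
\]
So each weighted integral in \eqref{BD} is bounded by a constant times the integral over $J$. This proves \eqref{step}.

Each application of \eqref{step} replaces $R^{1/2}\beta$ by its square root. After $O(\log(1/\epsilon))$ applications we have $R^{1/2}\beta\lesssim R^\epsilon$, and we finish with the triangle inequality. The total loss is $O(R^{C\epsilon})$, and $\epsilon$ is arbitrary.
\end{proof}

\appendix

\section{Bounds for Bessel functions}

We collect the classical bounds used above. Let $\nu\ge1/2$, $x>0$ and $\sigma=|x^2-\nu^2|^{1/2}+\nu^{2/3}$. Olver's uniform expansions (\cite{Olv}, \cite[10.20.4, 10.20.7]{DLMF}), together with the standard asymptotics for bounded $\nu$, give
\[
\sigma^{1/2}|J_\nu(x)|+\sigma^{-1/2}|xJ_\nu'(x)|\lesssim\exp\big(-c_0\nu^{-2}(\nu^2-x^2)_+^{3/2}\big)
\]
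and
\begin{equation}\label{norm}
J_\nu'(j_p)^2\asymp\theta_p/j_p.
\end{equation}
Taking $x=j_pr$, so that $\sigma=j_p|r^2-c_p^2|^{1/2}+\nu^{2/3}$, we obtain
\begin{equation}\label{phi}
|\varphi_p(r)|+\frac r\sigma|\varphi_p'(r)|\lesssim\Big(\frac{j_p}{\theta_p\sigma}\Big)^{1/2}\exp\big(-c_0j_pc_p^{-1/2}(c_p-r)_+^{3/2}\big).
\end{equation}
Treating $c_p\le3/4$ and $c_p>3/4$ separately, we deduce that
\begin{equation}\label{inner}
\varphi_p(r)^2\lesssim|r^2-c_p^2|^{-1/2}\qquad\text{for }r\le1/2.
\end{equation}
Finally, by \cite[10.14.1, 10.14.4]{DLMF},
\begin{equation}\label{small}
|J_\nu(x)|\le\min\Big\{1,\frac{(x/2)^\nu}{\nu!}\Big\},
\end{equation}
where the factorial is defined by Euler's gamma function. In particular $|J_\nu(x)|\lesssim x^\delta$ for $\nu\ge\delta$.

\end{document}
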